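\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newcommand{\B}{\mathbf{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\hF}{\hat{F}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tb}{\textbf}
\newcommand{\sq}{$\;\square$}
\newcommand{\head}[1]{\par\medskip\noindent\tb{#1}\;}
\newcommand{\step}[1]{\par\smallskip\emph{Step #1.}\;}
\newcommand{\Proof}{\par\smallskip\emph{Proof.}\;}
\newcommand{\Remark}{\par\medskip\emph{Remark.}\;}
\newcommand{\rf}[1]{\par\smallskip\noindent[#1]\;}

\begin{document}
\sloppy

\begin{center}
\Large\tb{Classification of Lipschitz proper holomorphic maps\\
between balls beyond the gap intervals}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1pc}
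\noindent\tb{Abstract}\;
Let $F:\B^n\to\B^N$ be a proper holomorphic map with bounded first
derivatives. We show that if $N<n(n+1)/2$, then $F$ is rational of degree
at most $(N-1)/(n-1)$. For $N$ up to the end of the last gap interval, and
for $N\le(\frac32-o(1))\,n^{5/3}$, we show that $F$ is equivalent to an
explicit map built from one matrix of norm at most $1$. Both the exponent
$5/3$ and the constant $3/2$ are sharp. For each $n\ge2$ we also construct
polynomial proper maps whose degree grows faster than linearly in $N$.
This disproves the degree conjecture of D'Angelo.

\vspace{1pc}
\noindent\tb{MS classification:} 32H02, 32H35

\vspace{1pc}
\begin{center}
\tb{\large Introduction}
\end{center}

In this paper we extend the classification in [Wa] of the proper
holomorphic maps between balls to much larger codimension and to much
weaker boundary regularity. Let $\B^n\subset\C^n$ be the unit ball. Two
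maps are called \emph{equivalent} if, after zero components are added, they
differ by automorphisms of the balls. Put
\[
D_j=(j+1)n-\tfrac12 j(j+1),\qquad 0\le j\le n-1 ,
\]
so that $D_1=2n-1$, $D_2=3n-3$, and $D_{n-1}=n(n+1)/2$.

Let $k\ge1$, and let $T:\C^n\otimes\C^k\to\C^{k-1}$ be linear with
$\|T\|\le1$. For $z\in\B^n$ the linear system
\[
x=T(z\otimes h),\qquad h=(1,x)\in\C^k,
\]
has a unique solution. We call
\begin{equation}\label{model}
F_T(z)=(I-T^*T)^{1/2}\,\bigl(z\otimes h(z)\bigr)
\end{equation}
a \emph{model of order $k$}. Every model is a rational proper map from
$\B^n$ to $\B^{kn}$ (Lemma 1). The model of order $1$ is the identity. The
choice $k=2$, $x=z_n\sin\phi$ gives, up to equivalence, the maps
$(z_1,\dots,z_{n-1},\,z_n\cos\phi,\,z\,z_n\sin\phi)$ of Whitney and D'Angelo.

\head{Theorem 1}
\emph{Let $F:\B^n\to\B^N$, $n\ge3$, be a proper holomorphic map which is
Lipschitz, for instance $C^1$ up to the boundary. Suppose $N<D_j$, where
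$1\le j\le n-1$.}

\emph{\tb{A}. $F$ is rational, and $\deg F\le (N-1)/(n-1)$.}

\emph{\tb{B}. If $j(j+1)/2<n$, then $F$ is equivalent to a model of order
at most $j$.}

\emph{\tb{C}. For each $\ep>0$ there is $n_\ep$ such that the conclusion of
\tb{B} also holds whenever $n\ge n_\ep$ and $N\le(\frac32-\ep)\,n^{5/3}$.}

\medskip
The range in \tb{C} is asymptotically optimal, and the degree bound in
\tb{A} is false for large $N$.

\head{Theorem 2}
\emph{\tb{A}. There are cubic polynomial proper maps $\B^n\to\B^N$, with
$N=(\frac32+o(1))\,n^{5/3}$ as $n\to\infty$, which are not equivalent to a
model of any order.}

\emph{\tb{B}. For each $n\ge2$ there is $c_n>0$ such that, for all large
$N$, some polynomial proper map $\B^n\to\B^N$ has degree at least
$c_nN^{1+\frac1{n(n-1)}}$. There is a polynomial proper map
$\B^3\to\B^{11}$ of degree $6$.}

\medskip
Huang proved that maps of class $C^2$ up to the boundary are equivalent to
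the linear embedding when $N<2n-1$ [Hu1], while continuity is not enough
[Do]. The rational maps with $N=2n-1$ and $N=2n$ were classified in [HJ]
and [Ha]. Wang [Wa] and Huang, Ji and Xu [HJX2] classified the $C^3$ maps
with $N<D_2$, $n\ge4$; our $n$ is $n+1$ in [Wa]. The case $N=D_2$ is
treated in [AHJY]. The gap conjecture of Huang, Ji and Yin [HJY1] asserts
that when $jn<N<D_j$, the image of a rational map lies in an affine
subspace of dimension $jn$. After the work in [HJY2][GN], it was recently
proved by Wang, Yue and Zhou [WYZ] through Ebenfelt's conjecture on sums of
squares [Eb]. It holds for $C^3$ maps as well, since these are rational
when $N<n(n+1)/2$ [Hu2][HJX1].

Theorem 1.\tb{B} implies this gap theorem, and it also determines the maps.
The gap intervals end near $\sqrt2\,n^{3/2}$, and Theorem 1.\tb{C}
continues the classification past them. By Theorem 1.\tb{A}, the hypotheses
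$C^2$ and $C^3$ in the results just quoted may be replaced by Lipschitz.

D'Angelo conjectured that a rational proper map has degree at most $2N-3$
for $n=2$, and at most $(N-1)/(n-1)$ for $n\ge3$. This is known for
monomial maps [DKR][LP], for geometric rank one and $n\geq3$ [HJX2], for
$N\le4n-6$ and $n\ge7$ [JY], and for $n=2$, $N\le4$ (see [HSY]).
Theorem 1.\tb{A} proves it for $N<n(n+1)/2$. Theorem 2.\tb{B} shows that it
fails in every source dimension.

Our proof studies the kernel $(1-\la F(z),F(w)\ra)/(1-\la z,w\ra)$. The
models are the maps for which it is positive of finite rank. For a
Lipschitz map we derive the CR Gau\ss\ equation almost everywhere on the
sphere, and Stokes' theorem carries the resulting rank bound into the ball.
This gives rationality. A negative square of the kernel then forces many
linear relations among its coefficients, and an algebraic lemma shows that
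there is no room for them when $N\le(\frac32-o(1))\,n^{5/3}$.

\section{Kernel of a proper map}

For a holomorphic map $F:\B^n\to\B^N$, put
\[
K(z,w)=\frac{1-\la F(z),F(w)\ra}{1-\la z,w\ra}.
\]
We say that $K$ is \emph{positive of rank $k$} if
$K(z,w)=\la h(z),h(w)\ra$, where $h$ is holomorphic with $k$ linearly
independent components. The Levi form of $\log K(z,z)$ is
\begin{equation}\label{X}
X_z(v)=\frac{|v|^2}{1-|z|^2}+\frac{|\la v,z\ra|^2}{(1-|z|^2)^2}
-\frac{|F'v|^2}{1-|F|^2}-\frac{|\la F'v,F\ra|^2}{(1-|F|^2)^2}.
\end{equation}
An automorphism of a ball multiplies $1-\la z,w\ra$ by a factor
$\chi(z)\overline{\chi(w)}$, with $\chi$ holomorphic and nowhere zero.
Hence $X$, and the positivity and the rank of $K$, are invariant under
equivalence. If $F(0)=0$, then $X_0(v)=|v|^2-|F'(0)v|^2$. By the Schwarz
lemma and invariance, $X\ge0$ everywhere.

\head{Definition.}
$\kappa=\kappa(F)$ is the maximum of the rank of $X_z$ over $z\in\B^n$.

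\medskip
The next lemma is the finite dimensional case of the realization of
multipliers of the Drury--Arveson space [BTV], together with a check of
properness. The case $n=1$ is allowed.

\head{Lemma 1}
\emph{A model of order $k$ is a rational proper map $\B^n\to\B^{kn}$ of
degree at most $k$, and its kernel is positive. Conversely, if $F(0)=0$ and
$K$ is positive of rank $k$, then $F$ agrees with a model of order $k$ up
to zero components and a unitary map.}

\Proof
The degree bound is Cramer's rule. From \eqref{model},
\[
|F_T|^2=|z|^2|h|^2-|x|^2=1-(1-|z|^2)|h|^2 .
\]
So the kernel is $\la h(z),h(w)\ra$, and $F_T$ is proper if $x$ is bounded.
Let $\pi$ be the orthogonal projection onto the span $E'$ of $x(\B^n)$.
Then $x$ solves the system $x=\pi T(z\otimes(1,x))$ in $E'$. Suppose this
system is singular at a unit vector $\zeta$, so that
$y=\pi T(\zeta\otimes(0,y))$ for some $0\ne y\in E'$. The contraction
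$\pi T$ preserves the norm of $\zeta\otimes(0,y)$, hence
$T^*y=\zeta\otimes(0,y)$. This gives
$\la x(z),y\ra=\la z,\zeta\ra\la x(z),y\ra$, so $y\perp E'$, which is
absurd. Thus $x$ is holomorphic on the closed ball.

Conversely, since $K(z,0)=1$ we may take $h=(1,x)$. The definition of $K$
then reads
\[
\la z\otimes h(z),w\otimes h(w)\ra=\la x(z),x(w)\ra+\la F(z),F(w)\ra .
\]
Hence
\begin{equation}\label{iso}
z\otimes h(z)\longmapsto (x(z),F(z))
\end{equation}
defines a linear isometry on the span of the vectors $z\otimes h(z)$. Let
$T$ be its first component, extended by zero on the orthogonal complement.
Then $\la F_T(z),F_T(w)\ra=\la F(z),F(w)\ra$, and the claim follows.\sq

\medskip
Positivity will come from the following algebraic lemma. Its second part is
the source of the exponent $5/3$ and of the constant $3/2$.

\head{Lemma 2}
\emph{Let $U,E$ be finite dimensional complex vector spaces, $\dim E=k$.
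Let $\xi:U\to E$ be a homogeneous polynomial map of positive degree whose
image spans $E$, and whose differential has rank at most $\kappa+1$. Let
$\D\subset U\otimes E$ be the span of the vectors $u\otimes\xi(u)$, let
$\nu$ be its codimension, and let $\mu:U\otimes E\to(U\otimes E)/\D$ be the
quotient map. Then
\begin{equation}\label{nu}
\nu\le\sum_{i=0}^{k-1}\min(\kappa,i),
\end{equation}
and for every $\eta\in E$,}
\begin{equation}\label{key}
\dim\mu(U\otimes\eta)\le(2k/3)^{3/2}+3k\lceil k^{1/3}\rceil .
\end{equation}

\Proof
Put $\T_u=d\xi_u(U)$. It contains $\xi(u)$ by Euler's identity.
Differentiating $\mu(u\otimes\xi(u))=0$ gives
\begin{equation}\label{swap}
\mu(U\otimes\xi(u))=\mu(u\otimes\T_u).
\end{equation}

\step1
Choose a basis $\xi(u_1),\dots,\xi(u_k)$ of $E$. The spaces
$\mu(U\otimes\xi(u_i))$ span the image of $\mu$. Modulo the first $i-1$ of
them, the map $t\mapsto\mu(u_i\otimes t)$ annihilates
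$\xi(u_1),\dots,\xi(u_i)$. By \eqref{swap}, the $i$-th space adds at most
$\min(\kappa,k-i)$ dimensions. This proves \eqref{nu}.

\step2
We use successive tangential projections, as in Terracini's lemma. We
construct subspaces
\[
U=P_0\supset P_1\supset\dots\supset P_r,\qquad
0=E_0\subset E_1\subset\dots\subset E_r=E,
\]
and new points $u_l\in P_l$, with the following properties. Here $\xi_l$ is
$\xi$ followed by the projection to $E/E_{l-1}$, and $e_l=\dim P_l$.

(a) $\xi_l(P_l)$ and $\xi_l(U)$ have the same Zariski closure, of dimension
$e_l$.

(b) The differential of $\xi_l$ at $u_l$ maps $P_l$ isomorphically onto
$E_l/E_{l-1}$.

Suppose $P_{l-1}$ and $E_{l-1}\ne E$ are given. By (a) for $l-1$, or
trivially if $l=1$, the sets $\xi_l(P_{l-1})$ and $\xi_l(U)\neq\{0\}$ have
the same irreducible closure. Choose $u_l\in P_{l-1}$ with
$\xi_l(u_l)\ne0$ at which the differential of $\xi_l|_{P_{l-1}}$ has
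maximal rank. By Euler's identity $u_l$ is not in the kernel of this
differential. Let $P_l\subset P_{l-1}$ be a complement to the kernel which
contains $u_l$, and define $E_l$ by (b). Then (a) follows by comparing
dimensions.

For $l>r$ put $P_l=0$, $e_l=0$, $E_l=E$. We have $e_1\ge e_2\ge\cdots$ and
$\sum_{l\geq1} e_l=k$, so $e_l\le k/l$. By (b), the map
$(v_l)\mapsto\sum\xi(v_l)$ from $P_1\times\dots\times P_r$ to $E$ is a
submersion at $(u_l)$, so its image contains an open set. Since \eqref{key}
is the vanishing of certain minors, it is enough to prove it for
$\eta=\sum\xi(v_l)$ with $v_l\in P_l$.

\step3
For such $\eta$, \eqref{swap} gives
$\mu(U\otimes\eta)\subset\sum_l\mu(v_l\otimes\T_{v_l})$. Let
$i=\lceil k^{1/3}\rceil$ and $s=\dim E_i$. By (a), every $\T_v$ has
dimension at most $e_1\le s$, and dimension at most $e_{i+1}\le k/i$ modulo
$E_i$. Fix an integer $m\ge i$, and group the terms as follows.
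\begin{itemize}
\item The terms with $l\le m$ contribute at most $ms$ dimensions.
\item The terms with $m<l\le i^2$ lie in the sum of
$\mu(P_{m+1}\otimes E_i)$ and a space of dimension at most
$i^2\cdot k/i=ki$.
\item The terms with $l>i^2$ lie in $\mu(P_{i^2+1}\otimes E)$, of dimension
at most $k^2/i^2\le ki$.
\end{itemize}
Hence $\dim\mu(U\otimes\eta)\le sc+2ki$, where
$c=\min_{m\ge i}(m+e_{m+1})$. On the other hand,
\[
k-s=\sum_{m\ge i}e_{m+1}\ge\sum_{m=i}^{c}(c-m)\ge\tfrac12(c-i)^2 .
\]
Therefore $\dim\mu(U\otimes\eta)\le s\sqrt{2(k-s)}+3ki$. The first term is
largest at $s=2k/3$, where it equals $(2k/3)^{3/2}$.\sq

\section{Rationality}

For $C^3$ maps, the rank bound and the rationality in this section are due
to Huang [Hu2] and to Huang, Ji and Xu [HJX1]. Equation \eqref{gauss} below
is the CR Gau\ss\ equation, obtained for $C^2$ maps in [Hu1]. The boundary
values of $X$ were used, for smooth maps, in [YZ].

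We need the subelliptic estimate of Rothschild and Stein [RS]. \emph{If
smooth real vector fields $Y_a$ on a compact manifold span the tangent
space together with their brackets, then for $1<p<\infty$ and smooth $f$,}
\begin{equation}\label{RS}
\|Y_aY_bf\|_p\le C_p\Bigl(\bigl\|\sum_cY_c^2f\bigr\|_p+\|f\|_p\Bigr).
\end{equation}

\head{Proposition 1}
\emph{If $F:\B^n\to\B^N$ is proper, holomorphic and Lipschitz, and $N<D_j$
with $1\le j\le n-1$, then $\kappa<j$.}

\Proof
We may assume $F(0)=0$, so that $K(z,z)\ge1$. The map $F$ extends
continuously to $S=\partial\B^n$, where $|F|=1$. The radial derivative
$g=\sum z_i\partial_iF$ is bounded and holomorphic. Let $\V$ be the
manifold of orthonormal pairs $(\zeta,v)$ in $\C^n$, with its invariant
probability measure. For $0<r<1$ put $\delta=1-r^2$, and expand
\[
F(r\zeta+tv)=\sum_{m\ge0}f_m(r)\,t^m,\qquad
g(r\zeta+tv)=\sum_{m\ge0}g_m(r)\,t^m,\qquad |t|^2<\delta .
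\]
The coefficients are homogeneous polynomials of degree $m$ in
$v\in\zeta^\perp$. Define nonnegative functions on $\V$ by
\[
\tau(r)^2=\sum_{m\ge3}\delta^{m-2}|f_m(r)|^2,\qquad
\gamma(r)^2=\sum_{m\ge1}\delta^m|g_m(r)|^2 .
\]

\step1
\emph{As $r\to1$, the functions $f_0,f_1,f_2$ converge in $L^p(\V)$ for
every $p<\infty$.}

For $f_0$ and $f_1$ this holds because $F$ and $F'$ are bounded and have
radial limits almost everywhere. For $f_2$, let $Y_a$ be the real and
imaginary parts of the fields
$L_{il}=\bar z_i\partial_l-\bar z_l\partial_i$ on $S$, $i<l$. For
holomorphic $f$ we have $\bar L_{il}f=0$ and
$\bar L_{il}L_{il}f=-z_i\partial_if-z_l\partial_lf$. So $\sum Y_c^2f$ is a
constant multiple of $\sum z_i\partial_if$. Moreover $L_{il}L_{i'l'}f$ is
the Hessian of $f$ evaluated on $L_{il},L_{i'l'}$, and
$v=\sum_{i,l}\zeta_iv_lL_{il}(\zeta)$ for $v\perp\zeta$. Applying
\eqref{RS} to $f(z)=F(rz)-F(r'z)$ shows that $r^2f_2(r)$ is Cauchy in
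$L^p(\V)$.

\step2
\emph{$\tau$ is uniformly bounded, and $\tau\to0$ in $L^2(\V)$.}

By Parseval's identity, $\gamma\le\sup|g|$. For fixed $t$ with
$|t|^2=\delta$, the point $r\zeta+tv$ is uniformly distributed on $S$.
Parseval's identity for the dilates of $g$, and Fatou's lemma, give
\[
\int_\V\gamma(r)^2\le\int_S|g(\zeta)|^2-\int_S|g(r\zeta)|^2
\longrightarrow0 ,
\]
where $S$ also carries its probability measure. Next,
$g_m=r\,\partial_rf_m+mf_m$, so that
$r^mf_m(r)=\int_0^rs^{m-1}g_m(s)\,ds$ for $m\geq1$. For $m\ge3$ and
$s\le r$ we have $\delta^{(m-2)/2}\le\delta^{1/2}(1-s^2)^{(m-3)/2}$. By
Minkowski's inequality,
\[
\tau(r)\le\frac{\delta^{1/2}}{r}\int_0^r\frac{\gamma(s)\,ds}{(1-s^2)^{3/2}} .
\]
The weight on the right has total mass $1$, and it concentrates at $s=1$ as
$r\to1$. The claim follows.

\step3
On the circle $|t|^2=\delta$ we have $|F(r\zeta+tv)|^2=1$. Put
\[
\lambda=K(r\zeta,r\zeta)=\frac{1-|f_0|^2}{\delta},\qquad
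b=\frac{\la f_1,f_0\ra}{\lambda\delta},\qquad M=|f_1|+|f_2|+\tau .
\]
The Fourier coefficients of order $0,1,2$ of this identity give
\begin{align*}
\lambda&=|f_1|^2+\delta\,(|f_2|^2+\tau^2),\\
\lambda b&=-\la f_2,f_1\ra+O(\delta^{1/2}M^2),\\
\la f_2,f_0\ra&=O(\delta^{1/2}M^2).
\end{align*}
By the first equation, \eqref{X} becomes
\begin{equation}\label{Xtan}
X_{r\zeta}(v)=\frac{|f_2|^2+\tau^2}{\lambda}-|b|^2 .
\end{equation}
Let $X'$ be the restriction of $X_{r\zeta}$ to $\zeta^\perp$. By
\eqref{Xtan} and Steps 1, 2, its trace is bounded in every $L^p(S)$,
$p<\infty$, as $r\to1$.

Choose a sequence $r\to1$ along which $f_0,f_1,f_2$ converge and $\tau\to0$
almost everywhere on $\V$. Then $\lambda$, $b$ and $X'(v)$ also converge
almost everywhere. Apart from $\tau$, these functions are homogeneous
polynomials of fixed degree in $v,\bar v$. So for almost every $\zeta$
their coefficients converge. Denote the limits by the same letters. Then
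$|f_0|=1$, $\lambda\ge1$, and for all $v\in\zeta^\perp$,
\begin{gather*}
|f_1|^2=\lambda|v|^2,\qquad \la f_1,f_0\ra=\la f_2,f_0\ra=0,\\
\la f_2,f_1\ra=-\lambda b\,|v|^2,\qquad
|f_2|^2=\lambda|v|^2\bigl(X'(v)+|b|^2\bigr).
\end{gather*}
The quadratic map $\phi=f_2+bf_1$ therefore satisfies
$\la\phi,f_0\ra=\la\phi,f_1\ra=0$ and
\begin{equation}\label{gauss}
|\phi(v)|^2=\lambda\,|v|^2X'(v).
\end{equation}
By polarization, $\phi$ takes values in the orthogonal complement of
$\C f_0+f_1(\zeta^\perp)$, which has dimension $N-n$. Write
$X'=\sum_{i=1}^\rho|\ell_i|^2$ with independent linear forms $\ell_i$. By
\eqref{gauss}, the components of $\phi$ span the space of quadrics in the
ideal $(\ell_1,\dots,\ell_\rho)$. In $n-1$ variables this space has
dimension $\sum_{i=1}^\rho(n-i)=D_\rho-n$. Hence $D_\rho\le N$, and
$\rho<j$.

\step4
Let $\sigma_j$ be the $j$-th elementary symmetric function of the
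eigenvalues. Along our sequence, $\sigma_j(X')$ tends to $0$ almost
everywhere on $S$ and is bounded in $L^2(S)$. So its integral tends to $0$.
Put $\omega=\mathrm i\partial\bar\partial\log K(z,z)$ and
$\theta=\mathrm i\bar\partial|z|^2$. Stokes' theorem gives
\[
\int_{|z|<r}\omega^j\wedge(d\theta)^{n-j}
=\int_{|z|=r}\omega^j\wedge(d\theta)^{n-1-j}\wedge\theta .
\]
Since $\theta$ vanishes on $\zeta^\perp$, this reads
\[
\int_{|z|<r}\sigma_j(X_z)\,dV=c\,r^{2n}\int_S\sigma_j(X')
\]
with a constant $c=c(n,j)$. The right side tends to $0$ and
$\sigma_j(X_z)\ge0$. Thus $\sigma_j(X_z)\equiv0$.\sq

\medskip
Let $U=\C^{n+1}$ with the form
$[u,u']=\sum_{i\ge1}u_i\bar u'_i-u_0\bar u'_0$, and use the same notation
on $\C^{N+1}$. A rational proper map $F$ of degree $d$ lifts to a
homogeneous polynomial map $\hF:U\to\C^{N+1}$ of degree $d$ whose
components have no common factor. As $\hF$ preserves null vectors,
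\begin{equation}\label{Q}
[\hF(u),\hF(u')]=[u,u']\,Q(u,u'),\qquad Q(u,u')=(\xi(u),\xi(u')).
\end{equation}
Here $(\,,)$ is a nondegenerate Hermitian form on a space $E$ of some
dimension $k$, and $\xi:U\to E$ is a homogeneous polynomial map of degree
$d-1$ whose image spans $E$. On $u_0=u_0'=1$ we have
$Q=\hF_0(u)\overline{\hF_0(u')}\,K$. So if $(\,,)$ is positive definite,
then $K$ is positive of rank $k$.

We use Forstneri\v c's theorem [Fo, Theorem 1.4]: \emph{a proper
holomorphic map $\B^n\to\B^N$, $n\ge2$, which is of class $C^{N-n+1}$ up to
an open piece of the boundary is rational.}

\head{Proposition 2}
\emph{If $F:\B^n\to\B^N$, $n\geq2$, is proper holomorphic and $\kappa<n$,
then $F$ is rational, and $d\xi$ has rank at most $\kappa+1$.}

\Proof
Let $0\ne v\in\ker X_a$. If $a=0$, $F(0)=0$ and $|v|=1$, then $|F'(0)v|=1$,
and the equality case of the Schwarz lemma gives $F(tv)=tF'(0)v$.
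Automorphisms are projective linear. Hence in general there is $b\in\C$
with
\begin{equation}\label{line}
F(a+tv)=F(a)+\frac{t\,F'(a)v}{1-bt}\qquad\text{for } a+tv\in\B^n .
\end{equation}
Comparing Taylor coefficients in $t$, we see that the triples $(a,v,b)$
satisfying \eqref{line} form a complex analytic subset of
$\B^n\times(\C^n\setminus0)\times\C$. It projects onto $\B^n$, and it is a
countable union of complex submanifolds. By Sard's theorem, the projection
has a holomorphic section $(a,v(a),b(a))$ near some point $a_0$.

The polynomial $(1-b(a_0)t)\det(I+t\,v'(a_0))$ is not zero. Fix $t$ on the
circle $|a_0+tv(a_0)|=1$ where it does not vanish. Then $a\mapsto a+tv(a)$
maps a neighborhood of $a_0$ biholomorphically onto a neighborhood of a
point of $S$, and \eqref{line} extends $F$ holomorphically to the latter.
By Forstneri\v c's theorem, $F$ is rational.

Let $L\subset U$ be the $2$-plane over a line $a+\C v$ with
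$0\neq v\in\ker X_a$. By \eqref{line}, $\hF|_L$ is an injective linear map
times a binary form $\varphi$ of degree $d-1$. For generic $u'$, the linear
form $[\,\cdot\,,u']|_L$ is prime to $\varphi$. So by \eqref{Q},
$Q(\cdot,u')|_L$ is a constant multiple of $\varphi$. Hence $\xi|_L$ is
$\varphi$ times a fixed vector. Thus the differential of the projectivized
map $[\xi]$ annihilates $\ker X_a$ wherever $\xi\neq0$, and its rank is at
most $\kappa$.\sq

\section{Proof of Theorem 1}

By Propositions 1 and 2, $F$ is rational and $\kappa\le j-1\le n-2$. We
normalize $F(0)=0$ and use the notation of \eqref{Q}. If $d=1$, then $K=1$
and $F$ is linear. So assume $d\ge2$.

\subsection*{The degree}

Restriction to mutually orthogonal subspaces was used by Gao and Ng [GN],
and along flags in [WYZ]. We combine it with the positivity of $K$ on
discs.

\step1
\emph{For a generic $2$-plane $L\subset U$, the components of $\xi|_L$ span
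all binary forms of degree $d-1$.}

The condition is Zariski open, so one such $L$ suffices. The base locus of
$\hF$ has codimension at least two and misses the origin of $\B^n$. Take a
projective line through the origin which avoids it, and let $L$ be the
corresponding $2$-plane. The restriction of $F$ to this disc has degree
$d$. Its kernel is positive by Pick's theorem, that is, because $F$ is a
contractive multiplier of the Hardy space of the disc. By Lemma 1 with
$n=1$, this kernel has rank at least $d$. So the components of $\xi|_L$
span a space of dimension at least $d$.

\step2
\emph{For a generic $2$-plane $L$, the components of $\hF|_L$ span all
binary forms of degree $d$.}

We have $\dim L^\perp=n-1\ge\kappa+1$. By Proposition 2, for $L$ in a dense
open set $\xi(L^\perp)$ is Zariski dense in $\xi(U)$, and so it spans $E$.
Let $u'\in L^\perp$ and $y\in U$. For $u\in L$ and real $t\neq0$,
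\[
t^{-1}[\hF(u),\hF(u'+ty)]=[u,y]\,Q(u,u'+ty).
\]
Letting $t\to0$, we see that $[u,y]\,(\xi(u),\xi(u'))$ is a linear
combination of the components of $\hF|_L$. By Step 1 these products span
all binary forms of degree $d$.

\step3
The conclusion of Step 2 is a Zariski open condition on $L$. The $2$-planes
on which $[\,,]$ is degenerate form a real hypersurface in the
Grassmannian, so one of them satisfies it. Write it as $L=\C p+\C e$, with
$[p,p]=[p,e]=0$ and $[e,e]=1$. The span of $\hF(L)$ has dimension $d+1$. It
contains the nonzero null vector $\hF(p)$, and is orthogonal to it by
\eqref{Q}. The form on $\hF(p)^\perp$ is semidefinite with kernel
$\C\hF(p)$, so it has rank $d$ on this span. Since $[\,,]$ has rank one on
$L$, the kernel $Q$ has rank $d$ on $L\times L$.

\step4
Consider flags $P_0\subset\dots\subset P_n=U$ with $\dim P_i=i+1$. Fix
$1\le i\le n-1$. There is a flag with $p\in P_{i-1}\subset L^\perp$ and
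$P_i=P_{i-1}+\C e$. For it, $L\subset P_i\cap P_{i-1}^\perp$, and hence
\begin{equation}\label{flag}
\operatorname{rank}\,Q|_{P_i\times P_{i-1}^\perp}\ge d .
\end{equation}
The flag manifold is connected, and \eqref{flag} fails only on a real
analytic subset. So a generic flag satisfies \eqref{flag} for all these
$i$.

For a generic flag, let $V_i$ be the span of the components of
$\hF|_{P_i}$. For $u'\in P_{i-1}^\perp$, the function
$[\hF(\cdot),\hF(u')]=[\,\cdot\,,u']\,Q(\cdot,u')$ on $P_i$ lies in the
kernel of the restriction $V_i\to V_{i-1}$. Its first factor is a multiple
of the linear form defining $P_{i-1}$ in $P_i$, and is nonzero for generic
$u'$. By \eqref{flag}, $\dim V_i\ge\dim V_{i-1}+d$ for $1\le i\le n-1$. In
the same way $\dim V_n\ge\dim V_{n-1}+1$. Since $\dim V_0=1$,
\[
N+1\ge\dim V_n\ge(n-1)d+2 .
\]
This proves \tb{A}.

\subsection*{The classification}

We apply Lemma 2 to $\xi$, and keep its notation $\D,\nu,\mu$.

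\step1
Give $U\otimes E$ the product of the forms $[\,,]$ and $(\,,)$, which is
nondegenerate. By \eqref{Q}, the vectors $u\otimes\xi(u)$ have the same
scalar products as the vectors $\hF(u)$. So the form on $\D$ has rank at
most $N+1$, and at most one negative square. Passing to a subspace of
codimension $\nu$ lowers the rank by at most $2\nu$. Hence
\begin{equation}\label{rank}
N+1\ge(n+1)k-2\nu .
\end{equation}

Suppose, until the end of Step 3, that $(\eta,\eta)<0$ for some
$\eta\in E$. If $(\,,)$ has $k_+$ positive and $k_-$ negative squares, then
$U\otimes E$ has $nk_-+k_+\ge n+k-1$ negative squares. Thus
\begin{equation}\label{neg1}
\nu\ge n+k-2 .
\end{equation}
Let $o=(1,0,\dots,0)$. The vector $o\otimes\xi(o)\in\D$ is negative, since
$K(0,0)=1$. It is orthogonal to the negative definite space
$o^\perp\otimes\eta$. Therefore $\D\cap(o^\perp\otimes\eta)=0$, and
\begin{equation}\label{neg2}
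\dim\mu(U\otimes\eta)\ge n .
\end{equation}

\step2
Case \tb{B}. By \eqref{nu} and \eqref{neg1}, $n+k-2\le\binom k2$. So
$\binom{k-1}2\ge n-1\ge\binom{j+1}2$, and $k\ge j+2$. (This first count is
the analogue of one in [GH][WYZ].) Since $\kappa\le j-1$, \eqref{nu} now
gives $\nu\le(j-1)k-\binom j2$. With \eqref{neg1},
\[
(j-2)k\ge n-2+\tbinom j2\ge j^2-1 .
\]
This forces $j\ge3$ and $k\ge j+3$. From \eqref{rank} and
$2n\ge j^2+j+2$ we get
\[
N+1\ge(n+3-2j)(j+3)+j(j-1)\ge D_j+\tfrac12(j^2-5j+22)>D_j ,
\]
which contradicts $N<D_j$.

\step3
Case \tb{C}. We may take $j$ minimal. Then $N\ge D_{j-1}\ge jn/2$, so
$\kappa<j\le3n^{2/3}$. By \eqref{key} and \eqref{neg2},
$k\ge(\frac32-o(1))\,n^{2/3}$. By \eqref{nu} and \eqref{rank},
\[
N+1\ge(n+1-2\kappa)\,k\ge\bigl(\tfrac32-o(1)\bigr)\,n^{5/3},
\]
where $o(1)$ depends only on $n$. For large $n$ this contradicts the
hypothesis.

\step4
In both cases $(\,,)$ is therefore positive definite. By Lemma 1, $F$ is
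equivalent to a model of order $k$. The number $\dim\D=(n+1)k-\nu$ is the
dimension of the span of the components of $h$ and $z\otimes h$. By
\eqref{iso}, these are linear combinations of the components of $h$ and
$F$. So $\dim\D\le k+N$, and \eqref{nu} gives
\[
N\ge nk-\nu\ge\sum_{i=0}^{k-1}\bigl(n-\min(\kappa,i)\bigr).
\]
If $k\ge j+1$, the right side is at least $\sum_{i=0}^j(n-i)=D_j$. Hence
$k\le j$.\sq

\section{Proof of Theorem 2}

In both parts we write $1$ on the sphere as a sum of squared moduli of
polynomials, not all constant. By the maximum principle, these are the
components of a proper map.

\medskip
Case \tb{A}. Let $c=\lceil n^{1/3}\rceil\ge2$ and $b=\lceil n/c\rceil$.
Divide the coordinates of $\C^n$ into blocks $x,y^2,\dots,y^b$ of length
$c$, completing the last block with zeros. Let $H$ be the span of the
quadrics
\[
x_lx_{l'}\ \ (l\ne l'),\qquad x_l^2-x_1^2,\qquad
g_i=\sum_lx_ly^i_l\ \ (2\le i\le b).
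\]
(Similar ideals were used by McCullough [Mc] to obtain large projective
dimension.) The quadric $f=x_1^2$ is not in $H$, because
$\sum_l\partial^2/\partial x_l^2$ annihilates $H$. Modulo the ideal
generated by $H$, however,
\[
x_lf\equiv x_lx_{l'}^2\equiv0\quad(l'\ne l),\qquad
y^i_lf\equiv x_lg_i\equiv0 .
\]
Let $q$ be a vector whose components form a basis of $H$. We have shown
that the components of $zf$ are linear combinations of those of
$z\otimes q$. Put $A=|q|^2-\ep'|f|^2$. For small $\ep'>0$, it follows that
$|z|^2A$ is a sum of at most $n\dim H$ squared moduli of cubics.

Let $K=1+\frac12|x|^2+\ep A$. Then
\[
1-(1-|z|^2)K=\bigl(|z|^2-\tfrac12|x|^2\bigr)
+\bigl(\tfrac12|z|^2|x|^2-\ep A\bigr)+\ep|z|^2A .
\]
The first term is a sum of $n$ squared moduli. For small $\ep>0$ the second
is a sum of at most $nc$ of them, since $f$ and $H$ lie in the span of the
components of $z\otimes x$. So the right side is $|F|^2$ for a cubic proper
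map $F$ with at most
\[
n\bigl(1+c+\tfrac12c(c+1)+b\bigr)=\bigl(\tfrac32+o(1)\bigr)\,n^{5/3}
\]
components. Its kernel is the polarization of $K$. This is not positive,
because $1$, $f$ and the components of $x$ and $q$ are linearly
independent. By Lemma 1, $F$ is not equivalent to a model.

\medskip
Case \tb{B}. Let $S^m\subset(\C^n)^{\otimes m}$ be the space of symmetric
tensors. We identify it with the forms of degree $m$ in the basis vectors
$e_1,\dots,e_n$. The monomials are orthogonal, and
$|e^\alpha|^2=\alpha!/m!$. For $z=\sum z_ie_i$ and $q\in S^m$, the product
$zq$ is the orthogonal projection of $z\otimes q$ to $S^{m+1}$. Fix
integers $a\ge\ell\ge1$.

\step1
Let $|z|=1$ and $p\in S^\ell$. We claim that $|z^ap|^2$ is a linear
combination of $|p|^2,|zp|^2,\dots,|z^\ell p|^2$, with real coefficients
independent of $z$ and $p$. By unitary invariance we may take $z=e_1$. If
$p^{(i)}$ is the part of $p$ of degree $i$ in $e_1$, then
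\[
|e_1^sp|^2=\frac{\ell!}{(\ell+s)!}\sum_{i=0}^{\ell}
(i+1)\cdots(i+s)\,|p^{(i)}|^2 .
\]
The coefficient is a polynomial in $i$ of degree exactly $s$. Those with
$0\le s\le\ell$ form a basis of the functions on $\{0,\dots,\ell\}$, which
proves the claim.

Put $Y_s=z\otimes z^sp-z^{s+1}p\in\C^n\otimes S^{\ell+s}$ for
$0\le s<\ell$, and $Y_\ell=z^\ell p$. On the sphere,
$|Y_s|^2=|z^sp|^2-|z^{s+1}p|^2$ for $s<\ell$. Hence $|p|^2=\sum|Y_s|^2$,
and $|z^ap|^2=\sum\gamma_s|Y_s|^2$ with real constants $\gamma_s$. Choose
$\ep>0$ with all $\ep\gamma_s<1$. Then
\begin{equation}\label{inner}
|p|^2=\ep\,|z^ap|^2+\sum_{s=0}^{\ell}(1-\ep\gamma_s)\,|Y_s|^2
\qquad\text{for } |z|=1,\ p\in S^\ell .
\end{equation}

\step2
We now choose $p$ as a polynomial in $z$. Let $m_1,\dots,m_r$ be the
monomials of degree $\ell$, scaled to norm $1$ and listed by nonincreasing
power of $e_1$. Here $r=\binom{\ell+n-1}{n-1}$. Write $p=\sum p_im_i$. In
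the orthonormal monomial basis of $S^{a+\ell}$, the coordinate of
$\sqrt\ep\,z^ap$ in the direction of $e_1^am_i$ has the form
\[
\Theta_i=c_i\,z_1^a\,p_i+\sum_{l<i}c_{il}(z)\,p_l ,
\]
with constants $c_i\ne0$ and forms $c_{il}$ of degree $a$. So we may define
recursively
\[
p_1=1,\qquad p_{i+1}=\Theta_i\quad(1\le i<r).
\]
By induction, $\Theta_i$ has degree exactly $ia$. In \eqref{inner}, the
terms $|p_2|^2,\dots,|p_r|^2$ on the left cancel the terms
$|\Theta_1|^2,\dots,|\Theta_{r-1}|^2$ on the right. What remains is
$1=|F|^2$ on the sphere, for a polynomial map $F$ which has $\Theta_r$ as a
component. Thus $\deg F\ge ra$, while the number of components is at most
\[
\dim S^{a+\ell}+n(\ell+1)\dim S^{2\ell}\le C_n\,(a^{n-1}+\ell^{\,n}).
\]
Take $a=\lceil\ell^{\,n/(n-1)}\rceil$. Then $F$ has at most
$C'_n\,\ell^{\,n}$ components, and degree at least
$\ell^{\,n+\frac1{n-1}}/(n-1)!$. Given a large $N$, choose
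$\ell=\lfloor(N/C'_n)^{1/n}\rfloor$ and add zero components. This proves
the first assertion.

\step3
For $\ell=1$ and $a=2$, the computation in Step 1 gives
\[
|p|^2=|z^2p|^2+\tfrac23\sum_{i<l}|z_ip_l-z_lp_i|^2\qquad\text{for }|z|=1 .
\]
Let $n=3$ and $(p_1,p_2,p_3)=(1,\,z_1^2,\,z_1^2z_2^2)$. The coordinates
$z_1^2p_1$ and $z_2^2p_2$ of $z^2p$ equal $p_2$ and $p_3$, so their squares
cancel. There remain the $1+6+1+3$ polynomials
\begin{gather*}
z_3^2\,p_3,\qquad
\tfrac1{\sqrt3}\,z_i\,(z_ip_l+2z_lp_i)\quad(i\ne l),\\
\sqrt{\tfrac23}\,(z_2z_3\,p_1+z_1z_3\,p_2+z_1z_2\,p_3),\qquad
\sqrt{\tfrac23}\,(z_ip_l-z_lp_i)\quad(i<l).
\end{gather*}
They define a proper map $\B^3\to\B^{11}$ of degree $6$, whereas
$(N-1)/(n-1)=5$.\sq

\Remark
The proof of the degree bound used the hypothesis on $N$ only through
$\kappa\le n-2$. So every proper holomorphic map with $\kappa\le n-2$ is
rational of degree at most $(N-1)/(n-1)$, whatever the codimension.

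\Remark
Theorems 1.\tb{C} and 2.\tb{A} determine the least $N$ at which a rational
map other than a model occurs only up to a factor $1+o(1)$. We have not
determined its exact value, nor which matrices $T$ give equivalent models.
The least $N$ at which the degree bound fails, and the true growth of the
maximal degree in $N$, also remain open.

\vspace{1pc}
\begin{center}
\tb{\large References}
\end{center}

\rf{AHJY} Andrews, J.; Huang, X.; Ji, S.; Yin, W.,
\emph{Mapping $\B^n$ into $\B^{3n-3}$}, Comm. Anal. Geom. 24 (2016)

\rf{BTV} Ball, J. A.; Trent, T. T.; Vinnikov, V.,
\emph{Interpolation and commutant lifting for multipliers on reproducing
kernel Hilbert spaces}, Oper. Theory Adv. Appl. 122 (2001)

\rf{DKR} D'Angelo, J. P.; Kos, \v S.; Riehl, E.,
\emph{A sharp bound for the degree of proper monomial mappings between
balls}, J. Geom. Anal. 13 (2003)

\rf{Do} Dor, A.,
\emph{Proper holomorphic maps between balls in one co-dimension},
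Ark. Mat. 28 (1990)

\rf{Eb} Ebenfelt, P.,
\emph{On the HJY gap conjecture in CR geometry vs.\ the SOS conjecture for
polynomials}, Contemp. Math. 681 (2017)

\rf{Fo} Forstneri\v c, F.,
\emph{Extending proper holomorphic mappings of positive codimension},
Invent. Math. 95 (1989)

\rf{GH} Grundmeier, D.; Halfpap Kacmarcik, J.,
\emph{An application of Macaulay's estimate to sums of squares problems in
several complex variables}, Proc. Amer. Math. Soc. 143 (2015)

\rf{GN} Gao, Y.; Ng, S.-C.,
\emph{A hyperplane restriction theorem for holomorphic mappings and its
application for the gap conjecture}, arXiv:2110.07673

\rf{Ha} Hamada, H.,
\emph{Rational proper holomorphic maps from $\B^n$ into $\B^{2n}$},
Math. Ann. 331 (2005)

\rf{HJ} Huang, X.; Ji, S.,
\emph{Mapping $\B^n$ into $\B^{2n-1}$}, Invent. Math. 145 (2001)

\rf{HJX1} Huang, X.; Ji, S.; Xu, D.,
\emph{Several results for holomorphic mappings from $\B^n$ into $\B^N$},
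Contemp. Math. 368 (2005)

\rf{HJX2} Huang, X.; Ji, S.; Xu, D.,
\emph{A new gap phenomenon for proper holomorphic mappings from $\B^n$ into
$\B^N$}, Math. Res. Lett. 13 (2006)

\rf{HJY1} Huang, X.; Ji, S.; Yin, W.,
\emph{Recent progress on two problems in several complex variables},
Proceedings of the ICCM 2007

\rf{HJY2} Huang, X.; Ji, S.; Yin, W.,
\emph{On the third gap for proper holomorphic maps between balls},
Math. Ann. 358 (2014)

\rf{HSY} Hu, T.; Shi, M.; Yuan, P.,
\emph{Sharp degree bound for rational proper maps from $\B^2$ to $\B^4$},
arXiv:2609.15698

\rf{Hu1} Huang, X.,
\emph{On a linearity problem for proper holomorphic maps between balls in
complex spaces of different dimensions}, J. Differential Geom. 51 (1999)

\rf{Hu2} Huang, X.,
\emph{On a semi-rigidity property for holomorphic maps},
Asian J. Math. 7 (2003)

\rf{JY} Ji, S.; Yin, W.,
\emph{D'Angelo conjecture in the third gap interval}, arXiv:1904.11661

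\rf{LP} Lebl, J.; Peters, H.,
\emph{Polynomials constant on a hyperplane and CR maps of spheres},
Illinois J. Math. 56 (2012)

\rf{Mc} McCullough, J.,
\emph{A family of ideals with few generators in low degree and large
projective dimension}, Proc. Amer. Math. Soc. 139 (2011)

\rf{RS} Rothschild, L. P.; Stein, E. M.,
\emph{Hypoelliptic differential operators and nilpotent groups},
Acta Math. 137 (1976)

\rf{Wa} Wang, S. H.,
\emph{A gap rigidity for proper holomorphic maps from $\B^{n+1}$ to
$\B^{3n-1}$}, arXiv:math/0604382

\rf{WYZ} Wang, Z.; Yue, C.; Zhou, X.,
\emph{A proof of Ebenfelt's weak SOS conjecture}, arXiv:2609.27665

\rf{YZ} Yuan, Y.; Zhang, Y.,
\emph{Rigidity for local holomorphic isometric embeddings from $\B^n$ into
$\B^{N_1}\times\dots\times\B^{N_m}$ up to conformal factors},
J. Differential Geom. 90 (2012)

\end{document}
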